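\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hdim}{\operatorname{H.dim}}

\title[Douady's principle at every parameter]{Douady's principle at every parameter and the multifractal spectrum of the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $c$ be any point of the Mandelbrot set. We prove that the distance from $c$ to the $n$-th equipotential is the same in the parameter plane and in the dynamical plane of $z^2+c$, up to a factor $\exp(Cn^{9/10})$ with $C$ an absolute constant. No assumption is made on the critical orbit. In particular, the harmonic measures of the Mandelbrot set and of the Julia set have the same upper and lower local dimensions at $c$.

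We then show that the integral means spectrum of the Mandelbrot set at each boundary point is given by the pressure of the corresponding polynomial, and we express the dimension spectrum of its harmonic measure in terms of entropy and Lyapunov exponents. The main tool is a uniform transversality estimate, which we derive from the isoperimetric inequality.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For $c\in\C$, write $f_c(z):=z^2+c$. Let $K_c$ be the set of points with bounded orbit, $J_c:=\partial K_c$ the \emph{Julia set}, and $\M:=\{c : c\in K_c\}$ the \emph{Mandelbrot set}. The Green functions of $K_c$ and $\M$ are
$$G_c(z):=\lim_{n\to\infty}2^{-n}\log^+|f_c^n(z)|,\qquad G_M(c):=G_c(c),$$
and their normalized Laplacians are the \emph{harmonic measures} $\nu_c$ and $\nu_M$.

Since the work of Douady and Hubbard \cite{DH}, one expects $\M$ near a parameter $c$ to look like $K_c$ near the critical value $c$. As in \cite{Ti}, we refer to this as \emph{Douady's principle}. Tiozzo \cite{Ti} proved a form of it for external angles. For real $c$, the angles of parameter rays landing on $[c,1/4]$ and the angles of dynamical rays landing on $J_c\cap\mathbb{R}$ form sets of the same Hausdorff dimension, namely the entropy divided by $\log 2$. He proved the same along principal veins. His theorem needs no hypothesis on the recurrence of the critical orbit, but it is combinatorial and does not see Euclidean sizes. The known forms of the principle which do compare sizes assume expansion along the critical orbit.

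The goal of this paper is to prove a metric form of the principle for all parameters at once. For $c\in\M$, let
$$r_n(c):=\dist\big(c,\{G_M\geq 2^{-n}\}\big),\qquad s_n(c):=\dist\big(c,\{G_c\geq 2^{-n}\}\big).$$
These measure how far one has to move the parameter, respectively the starting point of the orbit, in order to escape in about $n$ steps. Our main result is the following.

\begin{theorem}\label{main}
There is a constant $C$ such that, for every $n\geq1$:
\begin{enumerate}
\item for every $c\in\M$,
$$\left|\log\frac{r_n(c)}{s_n(c)}\right|\leq Cn^{9/10};$$
\item for every $c$ with $2^{-n}\leq G_M(c)<2^{1-n}$,
$$\left|\log\frac{\dist(c,\M)}{\dist(c,J_c)}\right|\leq Cn^{9/10}.$$
\end{enumerate}
\end{theorem}

The distances in the statement are typically exponentially small in $n$, so the error does not affect their exponential rates. The \emph{lower} and \emph{upper local dimensions} $\underline d(\nu,x)$ and $\overline d(\nu,x)$ of a measure $\nu$ are the lower and upper limits in $[0,\infty]$ of $\log\nu(B(x,r))/\log r$ as $r\to0$.

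\begin{corollary}\label{locdim}
For every $c\in\M$ we have
$$\underline d(\nu_M,c)=\underline d(\nu_c,c),\qquad \overline d(\nu_M,c)=\overline d(\nu_c,c).$$
\end{corollary}

Asymptotic similarity between $\M$ and $J_c$ was proved by Tan Lei \cite{Ta} at Misiurewicz parameters, and by Rivera-Letelier \cite{RL} at non-recurrent ones. The closest earlier work is that of Graczyk and \'Swi\c{a}tek \cite{GS2}, \cite{GS3}, who prove it at $\nu_M$-almost every parameter; such parameters are Collet--Eckmann \cite{GS1}, \cite{Sm}. Where they apply, these results are finer than ours. In all of them the two planes differ by the factor
$$T(c)=\sum_{k\geq0}\frac{1}{Df_c^k(c)},$$
and the series converges absolutely. Levin \cite{Le} showed that $T(c)\neq0$ whenever this is the case. For a general $c\in\partial\M$ the series diverges. Theorem \ref{main} rests on upper and lower bounds for such sums along escaping orbits, which depend only on the escape time (Theorem \ref{transv}).

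\subsection{Integral means}
Because Theorem \ref{main} has no exceptional parameters, it can be used to compute quantities to which every parameter contributes. Let $\Phi_M$ and $\Phi_c$ be the Riemann maps from $\{|w|>1\}$ to the complements of $\M$ and of $K_c$, for $c\in\M$. The \emph{integral means spectrum} of $\M$ is
$$\beta_M(t):=\limsup_{\rho\to1^+}\frac{\log\int_0^{2\pi}|\Phi_M'(\rho e^{i\theta})|^t\,d\theta}{|\log(\rho-1)|},\qquad t\in\mathbb{R},$$
and $\beta_c(t)$ is defined in the same way from $\Phi_c$; see \cite{Ma}, \cite{Po}. The \emph{local spectrum} $\beta_M(t;c)$ at $c\in\partial\M$ is obtained by integrating only over the $\theta$ with $|\Phi_M(\rho e^{i\theta})-c|<\epsilon$, and then letting $\epsilon\to0$.

If $\mu$ is an $f_c$-invariant probability measure, let $h_\mu$ be its entropy and $\chi_\mu:=\int\log|f_c'|\,d\mu$ its Lyapunov exponent. The \emph{pressure} is
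$$P(c,t):=\sup\{h_\mu-t\chi_\mu \ :\ \mu\textup{ invariant on }J_c\},$$
and we set $P^+:=\max\{P,0\}$. It is known that $\beta_c(t)=t-1+P(c,t)/\log2$ (see \cite{BMS}, together with \cite{PRS} for $t>0$ and \cite{MS} for $t<0$).

\begin{theorem}\label{means}
For every $c\in\partial\M$ and every $t\in\mathbb{R}$,
$$\beta_M(t;c)=t-1+\frac{P^+(c,t)}{\log2}=\max\{\beta_c(t),\,t-1\}.$$
Moreover, the upper limit defining $\beta_M(t)$ is a limit, and
$$\beta_M(t)=\max_{c\in\partial\M}\beta_c(t).$$
\end{theorem}

For instance, the curve $\{G_M=2^{-n}\}$ has length $\exp(n\max_{c\in\partial\M}P(c,1)+o(n))$. Also, the hyperbolic dimension of $J_c$ is the first zero of $P(c,\cdot)$ \cite{PRS}. Hence it can be read off any neighborhood of $c$ in parameter space, as the smallest $t$ with $\beta_M(t;c)=t-1$.

\subsection{Entropy and dimension}
The next theorem is a Euclidean counterpart of the formula of \cite{Ti}, in which the exponent $\log2$ of the doubling map is replaced by $\chi_\mu$. For an open set $U$ meeting $\partial\M$ and $0<\alpha<\infty$, let
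$$F_U(\alpha):=\sup\left\{\frac{h_\mu}{\chi_\mu}\ :\ c\in U\cap\partial\M,\ \mu\textup{ invariant on }J_c,\ \chi_\mu>\frac{\log2}{\alpha}\right\},$$
with $\sup\emptyset=0$. This function of $\alpha$ is non-decreasing and left continuous.

\begin{theorem}\label{spectrum}
For every $U$ and $\alpha$ as above,
$$\Hdim\{c\in U\cap\M\ :\ \underline d(\nu_M,c)<\alpha\}=F_U(\alpha).$$
If $F_U$ is continuous at $\alpha$, then also
$$\Hdim\{c\in U\cap\M\ :\ \underline d(\nu_M,c)=\overline d(\nu_M,c)=\alpha\}=F_U(\alpha).$$
\end{theorem}

By Shishikura's theorem \cite{Sh}, $F_U(\alpha)\to2$ as $\alpha\to\infty$.

\medskip
\noindent\textbf{Examples}
\begin{enumerate}
\item For $c=-2$ we have $J_c=[-2,2]$ and $s_n(c)\asymp4^{-n}$, so both local dimensions equal $1/2$. Here $P(c,t)=\max\{1-t,-2t\}\log2$, hence $\beta_M(t;-2)=\max\{0,|t|-1\}$.
\item For $c=1/4$ the critical value is in the interior of $K_c$, so $s_n(c)$ is bounded below. The parameter $1/4+\epsilon$ escapes in about $\pi/\sqrt\epsilon$ steps, so $r_n(c)\leq Cn^{-2}$. Thus the error in Theorem \ref{main} cannot be smaller than a multiple of $\log n$. We do not know whether this is its true order.
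\end{enumerate}

\subsection{Sketch of the argument}
For a point $z$ near $c$ which escapes at time $n$, we study the function $D(x)=\sum_kx^k/Df_c^k(z)$, whose value at $x=1$ is the ratio between the two planes. In section \ref{s:deriv} we show that its coefficients are subexponential. This bounds $|D(1)|$ from above.

The lower bound is the heart of the paper. A zero of $D$ near $1$ produces a quadratic differential which is almost invariant under push-forward. Such a differential has little area in the basin of infinity. Its poles can then be joined to infinity along external rays, by paths which are short in its own flat metric, and the isoperimetric inequality shows that it has little area anywhere (section \ref{s:iso}). This gives a zero-free disk of radius comparable to $n^{-3}$ around $1$, from which we deduce Theorem \ref{main} in section \ref{s:transv}.

The spectra are thereby reduced to sums of derivatives along critical orbits. We bound these sums from above in section \ref{s:upper} and from below in section \ref{s:lower}. Theorem \ref{spectrum} is proved in section \ref{s:dim}.

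\subsection{Remarks}
Several ingredients come from earlier work. The function $D$, for $z=c$, and the identity \eqref{ruelle} are due to Levin, Sodin and Yuditskii \cite{LSY}. Their use for transversality goes back to Tsujii \cite{Ts} and Levin \cite{Le}, and is an infinitesimal form of Thurston's contraction argument. The system of rays in section \ref{s:iso} is a spider in the sense of \cite{HS}. Proposition \ref{deriv} is a uniform, quantitative form of the theorem of Levin, Przytycki and Shen \cite{LPS} that the Lyapunov exponent of the critical value is non-negative in the absence of attracting cycles. It uses their idea of packing the points at which the orbit contracts; see also \cite{We}. Section \ref{s:upper} uses the bound periods of Benedicks and Carleson \cite{BC} and a covering argument modeled on Yomdin's \cite{Yo}. Section \ref{s:lower} follows Shishikura's method \cite{Sh} of copying hyperbolic sets into parameter space. Nothing depends on the local connectivity of $\M$.

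\section{Equipotentials and escaping orbits}

We recall some facts from \cite{DH}. The function $G_c(z)$ is continuous in $(c,z)$, and $G_c\circ f_c=2G_c$. The \emph{B\"ottcher coordinate} $\varphi_c$ maps $\{G_c>G_c(0)\}$ conformally onto $\{\log|w|>G_c(0)\}$. It is holomorphic in $(c,z)$, conjugates $f_c$ to $w\mapsto w^2$, and satisfies $\log|\varphi_c|=G_c$. The map $\varphi_M(c):=\varphi_c(c)$ is the inverse of $\Phi_M$.

All our parameters lie in the compact set $\{G_M\leq1\}$, so $G_c(0)\leq1/2$. We fix $R\geq2$ such that $\{G_c\leq8\}\subseteq B(0,R)$ for all of them. Until the end of section \ref{s:transv}, the letter $C$ and the symbol $\asymp$ refer to absolute constants. We drop the subscript $c$ when it is clear.

\begin{definition}
A pair $(c,z)$ has \emph{depth} $n\geq1$ if
$$G_M(c)\leq G_c(z)\qquad\textup{and}\qquad 2^{-n}\leq G_c(z)<2^{1-n}.$$
Write $z_k:=f_c^k(z)$. The pair is \emph{admissible} if $|z_k-c|\geq|z-c|$ for all $k\geq1$, and \emph{isolated} if $|z_k-c|\geq n^5|z-c|$ for all $k\geq1$.
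\end{definition}

A pair of the form $(c,c)$ is always isolated. For a pair of depth $n$ no $z_k$ is zero, and we set
$$A_k:=|Df_c^k(z)|,\qquad b_k:=\frac{A_k}{|z_k|}.$$
For $j\geq n$ we have $G(z_j)\geq2^{j-n}$, hence $|z_j|\geq C^{-1}\exp(2^{j-n})$. Therefore
\begin{equation}\label{tail}
A_{n+m}\geq C^{-1}4^mA_n\qquad\textup{for all }m\geq0.
\end{equation}
We can thus define, for $|x|<4$,
$$D(x):=\sum_{k\geq0}\frac{x^k}{Df_c^k(z)},\qquad T(c,z):=D(1).$$
By the chain rule, $\partial_cf_c^N(z)=Df_c^N(z)\sum_{k=1}^N1/Df_c^k(z)$. Letting $N\to\infty$, we get
\begin{equation}\label{ratio}
(\partial_c+\partial_z)\varphi_c(z)=T(c,z)\,\partial_z\varphi_c(z).
\end{equation}

We shall need three elementary lemmas. The second one is a version of an observation of Przytycki \cite{Pr}.

\begin{lemma}\label{distortion}
Let $0\leq i\leq k$, and suppose $|y-z_i|\sum_{j=i}^{k-1}b_j\leq A_i/10$. Then for $i\leq j\leq k$,
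$$|f^{j-i}(y)-z_j|\leq2\frac{A_j}{A_i}|y-z_i|,\qquad |Df^{j-i}(y)|\geq\frac{A_j}{2A_i}.$$
\end{lemma}

\begin{proof}
Put $y_j:=f^{j-i}(y)$ and $\epsilon_j:=(y_j-z_j)/z_j$. Then
$$y_{j+1}-z_{j+1}=f'(z_j)(y_j-z_j)(1+\epsilon_j/2),\qquad f'(y_j)=f'(z_j)(1+\epsilon_j).$$
If the first inequality holds for the indices smaller than $j$, then $\sum_{i\leq l<j}|\epsilon_l|\leq1/5$, and both inequalities follow for $j$.
\end{proof}

\begin{lemma}\label{returns}
If $y$ has unbounded orbit, $p\geq1$, and $|y|,|f^p(y)|\leq\delta$, then $\log(1/\delta)\leq Cp$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small, so $y,\dots,f^p(y)$ lie in $B(0,R)$. The set $f(B(0,2\delta))$ has diameter $8\delta^2$, and $|f'|\leq4R$ on $B(0,2R)$. If $8\delta^2(4R)^p<\delta$, then $f^p$ maps $B(0,2\delta)$ into itself, and the orbit of $y$ is bounded.
\end{proof}

\begin{lemma}\label{dimrate}
Let $K$ be $\M$, or $K_c$ with $c\in\M$. Let $G$ and $\nu$ be its Green function and harmonic measure. For $x\in K$, put $\rho_n:=\dist(x,\{G\geq2^{-n}\})$. Then
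$$\frac{\log2}{\underline d(\nu,x)}=\limsup_{n\to\infty}\frac1n\log\frac1{\rho_n},\qquad \frac{\log2}{\overline d(\nu,x)}=\liminf_{n\to\infty}\frac1n\log\frac1{\rho_n}.$$
\end{lemma}

\begin{proof}
For interior points all four terms vanish, so let $x\in\partial K$. Let $g(r)$ and $N(r)$ be the maximum and the mean of $G$ on $\partial B(x,r)$, and put $v(r):=\nu(B(x,r))$. Since $G\geq0$ is subharmonic, $N(r)\leq g(r)\leq3N(2r)$. By Jensen's formula $N(r)=\int_0^rv(s)\,ds/s$, and by Beurling's estimate $N(s)\leq C\sqrt s$ for $s\leq1$. Splitting the integral at $s=v(r)^2$, we get for small $r$
$$v(r/2)\log2\leq N(r)\leq Cv(r)+2v(r)\log(1/v(r)).$$
So the local dimensions are the lower and upper limits of $\log g(r)/\log r$. The claim follows, because $g$ is increasing and $g(\rho_n)=2^{-n}$.
\end{proof}

\section{The derivative along escaping orbits}\label{s:deriv}

\begin{proposition}\label{deriv}
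For every admissible pair and every $k\geq1$,
$$A_k\geq\exp(-Ck^{7/9}).$$
\end{proposition}

\begin{proof}
By \eqref{tail} we may assume that $k$ is at most the depth, so $|z_j|\leq R$ for $j\leq k$. Put $S_k:=0$ and, for $0\leq i<k$,
$$S_i:=\sum_{j=i}^{k-1}b_j,\qquad\rho_i:=\frac{A_i}{10S_i}.$$
For $i<j\leq k$ we have
\begin{equation}\label{noattr}
|z_j-z_i|\leq\rho_i/2\quad\Longrightarrow\quad A_j\geq A_i/5.
\end{equation}
Otherwise, by Lemma \ref{distortion}, $f^{j-i}$ would map $B(z_i,\rho_i)$ into itself, and $z$ would not escape.

Define $0=i_0<i_1<\dots<i_N=k$ by letting $i_{m+1}$ be the first $i$ with $S_i\leq S_{i_m}/2$. We call the intervals $[i_m,i_{m+1})$ \emph{stages}. We shall show that $A_k\geq200^{-N}$ and that $N\leq Ck^{3/4}\log(k+1)$, which implies the proposition.

\smallskip
(1) Call $i\in[1,k]$ a \emph{jump} if $S_{i-1}\geq100S_i$. Every jump is one of the $i_m$, and $k$ is a jump. At a jump, $b_{i-1}\geq99S_i$ and $b_{i-1}\geq S_{i-1}/2$. For every $i\geq1$,
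\begin{equation}\label{distc}
|z_i-c|=|z_{i-1}|^2=\frac{A_i}{2b_{i-1}},
\end{equation}
so $|z_i-c|\leq\rho_i/4$ if $i<k$ is a jump.

Let $i<k$ be zero or a jump, and let $j$ be the next jump. We claim that
\begin{equation}\label{run}
\frac{A_j}{A_i}\geq\frac{S_{j-1}}{40S_i}.
\end{equation}
Suppose first that $|z_j-c|\leq\rho_i/4$. Then also $|z_i-c|\leq\rho_i/4$; for $i=0$ this is admissibility. So \eqref{noattr} gives $A_j\geq A_i/5$, which implies \eqref{run}. If instead $|z_j-c|>\rho_i/4$, then \eqref{distc} gives $A_j\geq b_{j-1}\rho_i/2\geq S_{j-1}\rho_i/4$, which is \eqref{run}.

For each stage we have $S_{i_{m+1}-1}>S_{i_m}/2$, and $S_{i_{m+1}}>S_{i_m}/200$ unless $i_{m+1}$ is a jump. Hence, if $[i,j)$ consists of $N'$ stages, the right side of \eqref{run} is at least $200^{-N'}$. Multiplying over all jumps, we get $A_k\geq200^{-N}$.

\smallskip
(2) Let $L:=k^{1/4}$. At most $k/L$ stages are longer than $L$. In any other stage, the $b_j$ add up to at least $S_{i_m}/2$, so we can choose an index $j_m$ in it with
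$$b_{j_m}\geq\frac{S_{i_m}}{2L},\qquad\textup{hence}\qquad\rho_{j_m}\geq\frac{|z_{j_m}|}{20L}.$$
By Lemma \ref{returns}, at most $Ck/L$ of the points $z_{j_m}$ lie in $B(0,e^{-L})$.

Using a square grid in the coordinate $\log y$, cut the annulus $e^{-L}\leq|y|\leq R$ into at most $CL^3$ cells, such that $|y'-y|\leq|y|/(40L)$ whenever $y,y'$ lie in one cell. Suppose $m<m'$ and $z_{j_m},z_{j_{m'}}$ lie in one cell. Then \eqref{noattr} gives $b_{j_{m'}}\geq b_{j_m}/10$. On the other hand,
$$b_{j_{m'}}\leq S_{i_{m'}}\leq2^{m-m'}S_{i_m}\leq2^{m-m'}\cdot2Lb_{j_m}.$$
So $2^{m'-m}\leq20L$, and each cell accounts for at most $C\log(k+1)$ stages. Altogether $N\leq Ck/L+CL^3\log(k+1)$, as required.
\end{proof}

\section{An isoperimetric estimate for the transfer operator}\label{s:iso}

Fix a pair $(c,z)$ of depth $n$. The push-forward of quadratic differentials by $f=f_c$ is the operator
$$\LL q(y):=\sum_{f(y')=y}\frac{q(y')}{f'(y')^2}.$$
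By a change of variables, $\int_Y|\LL q|\leq\int_{f^{-1}(Y)}|q|$ for every measurable set $Y$, the integrals being with respect to area. Let
$$\Omega:=\{G_c<8\},\qquad\|q\|:=\int_\Omega|q|.$$
Since $f^{-1}(\Omega)\subseteq\Omega$, we have $\|\LL q\|\leq\|q\|$.

We shall use the isoperimetric inequality of Carleman and Beckenbach--Rad\'o \cite{Ca}, \cite{BR}. It states that if $V$ is a bounded simply connected domain with piecewise smooth boundary, and $q$ is holomorphic near $\overline V$, then
\begin{equation}\label{carleman}
4\pi\int_V|q|\leq\left(\int_{\partial V}|q|^{1/2}\,|dy|\right)^2.
\end{equation}
Here a boundary arc is counted twice if $V$ lies on both of its sides.

\begin{proposition}\label{gap}
Let $q$ be meromorphic on $\C$, with only simple poles, all belonging to $\{z_k:k\geq0\}$. Then
$$\|q\|\leq Cn^3\|q-\LL q\|.$$
\end{proposition}

\begin{proof}
Put $E:=q-\LL q$ and $\epsilon:=\|E\|$. The sets $Y_j:=\{2^{-j}\leq G<2^{1-j}\}$, $j\geq-2$, are disjoint subsets of $\Omega$, and $f^{-1}(Y_j)=Y_{j+1}$. From $q=\sum_{i<N}\LL^iE+\LL^Nq$ we get
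$$\int_{Y_j}|q|\leq\sum_{i<N}\int_{Y_{j+i}}|E|+\int_{Y_{j+N}}|q|.$$
The last term tends to zero as $N\to\infty$, because $q$ is integrable on $\Omega$. So $\int_{Y_j}|q|\leq\epsilon$ for each $j$, and the annulus $Y:=\{G(z)/2<G<8\}$ satisfies
\begin{equation}\label{outer}
\int_Y|q|\leq(n+4)\epsilon.
\end{equation}

Since $G(0)\leq G(z)/2$, the coordinate $w=\log\varphi_c$ embeds $Y$ in the half-cylinder $\{\operatorname{Re}w>0\}/2\pi i\mathbb{Z}$. We use the hyperbolic metric $|dw|/\operatorname{Re}w$, and write it on $Y$ as $\lambda(y)|dy|$.

Let $\Sigma$ be the union of the equipotential $\{G=4\}$ and of the segments of external rays which join it to the points $z_k$ with $G(z_k)\leq4$. There are at most $n+3$ such segments, each of hyperbolic length at most $(n+2)\log2$. Let $\Sigma_\tau$ be the closed hyperbolic $\tau$-neighborhood of $\Sigma$. Then $\Sigma_{1/4}$ lies in $Y$ and has hyperbolic area at most $Cn^2$. By the coarea formula, the Cauchy--Schwarz inequality and \eqref{outer},
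$$\int_0^{1/4}\left(\int_{\partial\Sigma_\tau}|q|^{1/2}|dy|\right)d\tau\leq\int_{\Sigma_{1/4}}|q|^{1/2}\lambda\leq C(n\epsilon)^{1/2}\,n.$$
So there is $\tau\in(0,1/4)$ with $\int_{\partial\Sigma_\tau}|q|^{1/2}|dy|\leq C(n^3\epsilon)^{1/2}$.

Consider the open set $V:=\{G<4\}\setminus\Sigma_\tau$. Its complement is connected, so its components are simply connected. Its boundary consists of finitely many analytic arcs of $\partial\Sigma_\tau$, and its closure contains no pole of $q$. Applying \eqref{carleman} to each component, we get $\int_V|q|\leq Cn^3\epsilon$. Since $\Omega=V\cup Y$, the claim follows from \eqref{outer}.
\end{proof}

\section{Uniform transversality}\label{s:transv}

\begin{theorem}\label{transv}
There are constants $C$ and $n_0$ such that, for a pair $(c,z)$ of depth $n$:
\begin{enumerate}
\item if the pair is admissible, then $|T(c,z)|\leq\exp(Cn^{7/9})$;
\item if the pair is isolated and $n\geq n_0$, then $|T(c,z)|\geq\exp(-Cn^{9/10})$.
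\end{enumerate}
\end{theorem}

To pass from a zero-free disk to a lower bound we use the following lemma, in the spirit of Erd\H{o}s and Tur\'an \cite{ET}.

\begin{lemma}\label{minmod}
Let $1\leq H\leq n/100$ and $0<\gamma\leq1/2$. Let $D$ be holomorphic on $B(0,2)$, with $D(0)=1$ and $|D(x)|\leq e^H\max\{1,|x|\}^n$. If $D$ has no zeros in $B(1,\gamma)$, then
$$\log|D(1)|\geq-C\sqrt{nH}\log(1/\gamma).$$
\end{lemma}

\begin{proof}
Let $\eta:=\sqrt{H/n}\leq1/10$. On the unit circle the function $H-\log|D|$ is non-negative, and by Jensen's inequality its mean is at most $H$. So there is $x_0=e^{i\theta}$, with $|\theta|\leq\eta$, such that $\log|D(x_0)|\geq-\pi H/\eta=-\pi\sqrt{nH}$. On the disk $\Delta:=B(x_0,4\eta)$ we have $\log|D|\leq H+4\eta n\leq5\sqrt{nH}$. Thus $u:=5\sqrt{nH}-\log|D|$ is non-negative on $\Delta$, and $u(x_0)\leq9\sqrt{nH}$.

Write $u=u_0+\sum_ig(\cdot,x_i)$, where $u_0\geq0$ is harmonic, $g$ is the Green function of $\Delta$, and the $x_i$, $i\geq1$, are the zeros of $D$ in $\Delta$. By Harnack's inequality, $u_0(1)\leq3u_0(x_0)$, and $g(1,x_i)\leq3g(x_0,x_i)$ if $|x_i-x_0|\geq2\eta$. For the other zeros, $g(x_0,x_i)\geq\log2$ and $g(1,x_i)\leq\log(8\eta/\gamma)\leq\log(1/\gamma)$. Hence $u(1)\leq C\log(1/\gamma)\,u(x_0)$.
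\end{proof}

\begin{proof}[Proof of Theorem \ref{transv}]
By Proposition \ref{deriv} and \eqref{tail}, an admissible pair satisfies
\begin{equation}\label{Dbound}
|D(x)|\leq\exp(Cn^{7/9})\max\{1,|x|\}^n\qquad\textup{for }|x|\leq2.
\end{equation}
This proves (1). For (2), it is enough to show that $D$ has no zeros in $B(1,\gamma)$, where $\gamma:=1/(2C_1n^3)$ and $C_1\geq1$ is the constant of Proposition \ref{gap}. Indeed, \eqref{Dbound} and Lemma \ref{minmod} then give $\log|D(1)|\geq-Cn^{8/9}\log n$.

Suppose that $D(x)=0$ and $|x-1|<\gamma$, and consider
$$q(y):=\sum_{k\geq0}\frac{x^k}{Df^k(z)}\,\frac1{y-z_k}.$$
For $a\neq0$, a direct computation gives
$$\LL\left(\frac1{y-a}\right)=\frac1{f'(a)}\left(\frac1{y-f(a)}-\frac1{y-c}\right).$$
Summing over the orbit, we obtain
\begin{equation}\label{ruelle}
q-x\LL q=\frac1{y-z}+\frac{D(x)-1}{y-c}=\frac{z-c}{(y-z)(y-c)}.
\end{equation}

Let $d:=\min_{k\geq1}|z_k-c|$, so that $0<d\leq2R$ and $|z-c|\leq dn^{-5}$. We have $\log(1/d)\leq Cn$. Indeed, if $d$ is small, the minimum is attained at some $k\leq n$, and Lemma \ref{returns} applies to a preimage $y$ of $z$, since $|y|\leq\sqrt d$ and $|f^k(y)|=|z_{k-1}|=\sqrt d$.

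The right side of \eqref{ruelle} has norm at most $C|z-c|\log(C/|z-c|)$, which is at most $Cdn^{-4}$. By Proposition \ref{gap},
$$\|q\|\leq C_1n^3\big(Cdn^{-4}+\gamma\|q\|\big),\qquad\textup{so}\qquad\|q\|\leq Cd/n.$$
On the other hand, $q$ has residue $1$ at $z$, and no other pole in a disk $B(z,d/C)\subseteq\Omega$. The integral of $|q|$ along each circle around $z$ in this disk is at least $2\pi$, so $\|q\|\geq d/C$. This is a contradiction for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For bounded $n$, all the distances involved are bounded above and below. So we assume that $n$ is large.

We start with (2). By Koebe's theorem and Harnack's inequality,
$$\dist(c,\M)\asymp\frac{2^{-n}}{|\varphi_M'(c)|},\qquad\dist(c,J_c)\asymp\frac{2^{-n}}{|\varphi_c'(c)|}.$$
By \eqref{ratio}, $\varphi_M'(c)=T(c,c)\varphi_c'(c)$. So (2) follows from Theorem \ref{transv}.

For (1), fix $c\in\M$. Given $m\geq1$ and an angle $\theta$, the function
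$$y_{m,\theta}(a):=\varphi_a^{-1}\big(e^{2^{-m}+i\theta}\big)-a$$
is holomorphic near the set $\{G_M\leq2^{-m}\}$. On this set the pair $(a,a+y_{m,\theta}(a))$ has depth $m$, and by \eqref{ratio}
\begin{equation}\label{speed}
y_{m,\theta}'(a)=-T\big(a,a+y_{m,\theta}(a)\big).
\end{equation}

\smallskip
\emph{Upper bound for $s_n$.} Let $c'$ be a point of $\{G_M\geq2^{-n}\}$ closest to $c$. For $a$ in the segment $[c,c']$, let
$$s(a):=\min_\theta|y_{n,\theta}(a)|=\dist\big(a,\{G_a\geq2^{-n}\}\big).$$
This function is Lipschitz, with $s(c)=s_n(c)$ and $s(c')=0$. If $\theta$ realizes the minimum at $a$, the pair $(a,a+y_{n,\theta}(a))$ is admissible, because the set $\{G_a\geq2^{-n}\}$ is forward invariant. Moreover, $|y_{n,\theta}|$ touches $s$ from above at $a$. By \eqref{speed} and Theorem \ref{transv}(1), the derivative of $s$ along the segment is at most $\exp(Cn^{7/9})$ in absolute value, wherever it exists. Hence $s_n(c)\leq\exp(Cn^{7/9})\,r_n(c)$.

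\smallskip
\emph{Upper bound for $r_n$.} Write $s_m:=s_m(c)$, for any integer $m$. Since $r_n(c)\leq C$, we may assume that $s_n\leq\exp(-n^{9/10})$.

Let $p:=\lceil\sqrt n\,\rceil$, and let $m$ be the first term of the sequence $n,n-p,n-2p,\dots$ for which $s_{m-p}\geq n^5s_m$. Such a term exists and is larger than $n_0$. Otherwise we would have $s_{n_0}\leq n^{5\sqrt n+5}s_n$, whereas $s_{n_0}\geq C^{-1}$. By construction,
\begin{equation}\label{sm}
n^5s_m\leq n^{5\sqrt n+5}s_n\leq\exp(-n^{9/10}/2).
\end{equation}

Choose $\theta$ such that $y:=y_{m,\theta}$ satisfies $|y(c)|=s_m$, and let $z:=c+y(c)$. We claim that the pair $(c,z)$ is isolated. For $k\geq p$ we have $|z_k-c|\geq s_{m-p}\geq n^5s_m$. Suppose $|z_k-c|<n^5s_m$ for some $1\leq k<p$. Then Lemma \ref{returns}, applied to a preimage of $z$, and \eqref{sm} give $n^{9/10}\leq Cp$, which is false. This proves the claim, and so $|y'(c)|\geq\exp(-Cn^{9/10})$ by Theorem \ref{transv}(2).

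On the disk $B(c,r_n(c))$ we have $G_M<2^{-m}$, so $y$ does not vanish there. Thus $\log(2R/|y|)$ is a positive harmonic function on this disk, and by Harnack's inequality
$$\frac{|y'(c)|}{s_m}\leq\frac2{r_n(c)}\log\frac{2R}{s_m}.$$
Finally, $s_m\geq C^{-1}(2R)^{-m}$, because $|Df^m|\leq(2R)^m$ on $B(c,s_m)$, while $f^m(c)$ and $f^m(z)$ have potentials $0$ and $1$. We conclude that
$$r_n(c)\leq Cn\,s_m\exp(Cn^{9/10})\leq s_n\exp(C'n^{9/10})$$
by \eqref{sm}. \qed

\medskip
Corollary \ref{locdim} follows from Theorem \ref{main}(1) and Lemma \ref{dimrate}.

\section{Counting parameters}\label{s:upper}

From now on, constants may depend on the data fixed in each argument. Let
$$X_n:=\{a\notin\M\ :\ \varphi_M(a)^{2^n}=e\},$$
a set of $2^n$ points with equally spaced angles on the equipotential $\{G_M=2^{-n}\}$. Equivalently, $a\in X_n$ if $f_a^n(a)=\zeta(a)$, where $\zeta(a):=\varphi_a^{-1}(e)$. For $a\in X_n$ we write $a_j:=f_a^j(a)$.

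Differentiating $\varphi_a^{2^n}=\varphi_a\circ f_a^n$ gives $2^n|\varphi_a'(a)|\asymp|Df_a^n(a)|$. So by Theorem \ref{main}(2) and its proof,
\begin{equation}\label{size}
\dist(a,\M)=e^{o(n)}|Df_a^n(a)|^{-1}\qquad\textup{uniformly for }a\in X_n.
\end{equation}
We are thus led to the sums
$$Z_n(t,U):=\sum_{a\in X_n\cap U}|Df_a^n(a)|^{-t}.$$

\begin{proposition}\label{upper}
For $c\in\partial\M$, $t\in\mathbb{R}$ and $\eta>0$, there is a neighborhood $U$ of $c$ such that
$$\limsup_{n\to\infty}\frac1n\log Z_n(t,U)\leq P^+(c,t)+\eta.$$
\end{proposition}

To compare the orbits $(a_j)$ with orbits of $f_c$, we have to show that few parameters share the same approximate orbit, and to control close returns to the critical point.

\subsection{Parameters with nearby orbits}

\begin{lemma}\label{cover}
Let $\Delta$ be a closed disk and $m\geq1$. Let $g$ be holomorphic, with $|g|\leq e^m$, on the concentric open disk $2\Delta$ of twice the radius. Then $\Delta\cap\{|g|\leq1\}$ is covered by at most $Cm^4$ closed disks $\Delta'$ such that $2\Delta'\subseteq2\Delta$ and $|g|\leq10$ on $2\Delta'$. Here $C$ is absolute.
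\end{lemma}

\begin{proof}
We may take $\Delta$ to be the unit disk. On $\frac32\Delta$ we have $|g'|\leq2e^m$ and $|g-Q|\leq1$, where $Q$ is the Taylor polynomial of a suitable order $d\asymp m$. Let $Z$ be the set of roots of $Q$, taken to be empty if $Q$ is constant. For $y\in\Delta$ with $|g(y)|\leq1$, let
$$\rho(y):=\max\left\{\frac{e^{-m}}{10},\ \frac{\min\{1,\dist(y,Z)\}}{10d}\right\}.$$
Then $|g|\leq10$ on $B(y,2\rho(y))$. If the first term is the larger one, this follows from the bound on $g'$. Otherwise, factoring $Q$ gives $|Q|\leq2(1+\frac1{5d})^d\leq3$ on this disk.

Group the points $y$ according to the integer $i$ with $2^{-i}\leq\rho(y)<2^{1-i}$. There are at most $Cm$ groups. Each lies within distance $20d\,2^{-i}$ of $Z\cup\{0\}$, so a maximal $2^{-i}$-separated subset of it has at most $Cd^3$ points. The disks of radius $\rho(y)$ around these points form the required cover.
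\end{proof}

\begin{lemma}\label{mult}
For every $\eta>0$ there is $\epsilon>0$ such that, for all large $n$ and all $a\in X_n$,
$$\#\{a'\in X_n\ :\ |a'_j-a_j|\leq\epsilon\textup{ for }0\leq j\leq n\}\leq e^{\eta n}.$$
\end{lemma}

\begin{proof}
Fix a large integer $m$. For $j=0,m,2m,\dots$ and finally $j=n$, we cover the set in question by disks $\Delta$ such that
$$|u-a|\leq10\epsilon\quad\textup{and}\quad|f_u^j(u)-a_j|\leq10\epsilon\qquad\textup{for all }u\in2\Delta.$$
For $j=0$ one disk is enough. Suppose $\Delta$ is a disk for time $j$, and let $j'\leq j+m$ be the next time. If $\epsilon$ is small in terms of $m$, the function $g(u):=(f_u^{j'}(u)-a_{j'})/\epsilon$ is bounded by $e^{Cm}$ on $2\Delta$, with $C$ absolute. Lemma \ref{cover} then replaces $\Delta$ with at most $Cm^4$ disks for time $j'$. We end with at most $(Cm^4)^{n/m+1}$ disks, which is less than $e^{\eta n}$ if $m$ and then $n$ are large.

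On each final disk, $\varphi_u(f_u^n(u))$ is close to $e$. So the disk lies outside $\M$, and $\varphi_M^{2^n}$ is close to $e$ on it. Since the disk is connected and $\varphi_M$ is injective, it contains at most one point of $X_n$.
\end{proof}

\subsection{Bound periods}
Fix a small $\tau\in(0,1/20)$. Let $a\in X_n$, and let $A_i$ and $b_i$ refer to the pair $(a,a)$. The \emph{bound period} of a time $j<n$ is the first $p\geq0$ such that
$$|a_j|^2\,b_p\geq\frac{\tau}{(p+1)^2}.$$

\begin{lemma}\label{bound}
The bound period exists, and $j+p<n$. Moreover,
\begin{equation}\label{copy}
|a_{j+1+i}-a_i|\leq\frac{2R\tau}{(i+1)^2}\qquad\textup{for }0\leq i<p.
\end{equation}
Given $c\in\partial\M$, $\eta>0$ and $p_0$, if $|a-c|$ and $|a_j|$ are small enough then
$$p\geq p_0\qquad\textup{and}\qquad|Df_a^{p+1}(a_j)|\geq e^{-\eta p}.$$
\end{lemma}

\begin{proof}
We have $|a_{j+1}-a_0|=|a_j|^2$. So Lemma \ref{distortion} applies to $y=a_{j+1}$ up to time $p$, where for the moment we allow $p=\infty$. It gives \eqref{copy} for $i<\min\{p,n\}$. If $j+p\geq n$, we can take $i=n-j-1$, and get $|a_n-a_i|\leq2R\tau$. Since $G_a(a_n)=1$ and $G_a(a_i)\leq1/2$, this is impossible for small $\tau$. So $j+p<n$.

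Lemma \ref{distortion} also gives $|Df_a^{p+1}(a_j)|\geq|a_j|A_p$, and
$$(|a_j|A_p)^2=|a_j|^2b_p\cdot|a_p|A_p\geq\frac{\tau A_{p+1}}{2(p+1)^2}.$$
By Proposition \ref{deriv}, this is at least $e^{-2\eta p}$ when $p$ is large. Finally, $0$ is not periodic for $f_c$, so each $b_i$ is bounded for $a$ near $c$. Hence $p\to\infty$ as $a\to c$ and $a_j\to0$.
\end{proof}

\subsection{Truncated pressure}
Fix $c\in\partial\M$ and $t\in\mathbb{R}$. For $L>0$ put
$$\psi_L(z):=-t\log\big(2\max\{|z|,e^{-L}\}\big),$$
and let $P_L$ be the topological pressure of this continuous function for $f_c$ on $K_c$.

\begin{lemma}\label{trunc}
If $t\geq0$, then $P_L\leq P^+(c,t)$ for all $L$. If $t<0$, then $\lim_{L\to\infty}P_L\leq P^+(c,t)$.
\end{lemma}

\begin{proof}
Since $f_c$ has no attracting cycle, an ergodic measure on $K_c$ lives either on $J_c$ or in a cycle of Siegel disks. In the second case $h_\mu=\chi_\mu=0$. By ergodic decomposition, $h_\mu-t\chi_\mu\leq P^+(c,t)$ for all invariant $\mu$ on $K_c$. For $t\geq0$ we have $\psi_L\leq-t\log|f_c'|$, and the variational principle \cite{Wa} gives the claim.

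For $t<0$, the functions $\psi_L$ decrease to $-t\log|f_c'|$. Entropy is upper semicontinuous in $\mu$ \cite{Ne}, so $\psi_L$ has an equilibrium state $\mu_L$. Let $\mu$ be a limit point of the $\mu_L$. Then $\lim P_L\leq h_\mu+\int\psi_{L'}\,d\mu$ for every $L'$, and we let $L'\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{upper}}
It is enough to obtain the bound with $C\eta$ in place of $\eta$, where $C$ depends only on $t$. Take $\epsilon$ from Lemma \ref{mult}, choose $\tau$ with $16R\tau\leq\epsilon$, and let $Y$ be a finite $\epsilon/4$-dense subset of $B(0,R)$. We first assume $t\geq0$.

\smallskip
\emph{Step 1: choice of scales.} Given $L>0$, we define $L'>L$ as follows. Choose $\epsilon'\leq\epsilon/4$ such that $\psi_L$ varies by at most $\eta$ between points of $B(0,R)$ at distance at most $\epsilon'$. By Lemma \ref{trunc} and the definition of pressure, there are an integer $m$ and an $(m,\epsilon'/2)$-spanning set $F\subseteq K_c$ with
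\begin{equation}\label{span}
\sum_{x\in F}\exp\Big(\sum_{l<m}\psi_L(f_c^l(x))\Big)\leq e^{m(P^+(c,t)+\eta)}.
\end{equation}
Let $W:=\#Y\cdot\exp(\sup_{B(0,R)}|\psi_L|)$. Choose $p_0\geq1$ so large that $W^{m/p_0}\leq e^\eta$ and that, for large $n$, the set $\{0,\dots,n\}$ has at most $e^{\eta n}$ subsets of size at most $2n/p_0$. Finally, choose $L'>L$ such that $e^{-L'}\leq\epsilon/4$, and such that the last conclusion of Lemma \ref{bound} holds whenever $|a_j|<e^{-L'}$ and $a$ is close to $c$.

Put $L_0:=1$ and $L_{i+1}:=L_i'$. For $a\in X_n$, let $\ell_j:=\log^+(1/|a_j|)$. By Proposition \ref{deriv},
$$\sum_{j<n}\ell_j\leq n\log(2R)-\log|Df_a^n(a)|\leq Cn.$$
So for some $i\leq1/\eta$, the pair $(L,L')=(L_i,L_{i+1})$ satisfies
\begin{equation}\label{window}
\sum_{j<n\,:\,L<\ell_j\leq L'}\ell_j\leq C\eta n.
\end{equation}
There are finitely many such pairs. We may therefore fix one of them, together with its $\epsilon',m,F,p_0$, and sum only over the $a$ which satisfy \eqref{window}.

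By continuity of the Green function, there are a neighborhood $U$ of $c$ and an integer $n_1$ with the following property. If $a\in X_n\cap U$ and $j\leq n-n_1$, then $a_j$ is so close to $K_c$ that some $x\in F$ satisfies
\begin{equation}\label{shadow}
|a_{j+l}-f_c^l(x)|\leq\epsilon'\qquad\textup{for }0\leq l<m.
\end{equation}
We also take $U$ so small that Lemma \ref{bound} applies and that $\zeta(U)$ has diameter at most $\epsilon$.

\smallskip
\emph{Step 2: coding.} Read the times $0\leq j<n$ in order. When $\ell_j>L'$, and $j$ is not in an earlier bound interval, call $[j,j+p]$ a \emph{bound interval}, where $p$ is the bound period of $j$. There are at most $n/p_0$ bound intervals. The other times are \emph{free}.

Cut each maximal interval of free times, from the left, into \emph{blocks} of length $m$, keeping only those which start by time $n-n_1$. At most $mn/p_0+O(1)$ free times are left over. Label each block with a point $x\in F$ satisfying \eqref{shadow}, and each leftover time $j$ with a point of $Y$ within $\epsilon/4$ of $a_j$. The \emph{code} of $a$ consists of the positions of the bound intervals and of all the labels.

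Suppose $a$ and $a'$ have the same code. Then $|a_j-a'_j|\leq\epsilon/2$ at the free times and at the first time of each bound interval. Any other time smaller than $n$ has the form $j+1+i$ as in \eqref{copy}, so
$$|a_{j+1+i}-a'_{j+1+i}|\leq|a_i-a_i'|+\frac{4R\tau}{(i+1)^2}.$$
When we iterate this inequality, the indices $i$ strictly decrease. Hence the two orbits stay within $\epsilon/2+8R\tau\leq\epsilon$ of each other up to time $n$. By Lemma \ref{mult}, each code belongs to at most $e^{\eta n}$ parameters.

\smallskip
\emph{Step 3: summation.} Write $|Df_a^n(a)|^{-t}=\prod_{j<n}|2a_j|^{-t}$. By Lemma \ref{bound}, the bound intervals contribute at most $e^{t\eta n}$ in total. By \eqref{window}, replacing $|2a_j|^{-t}$ with $e^{\psi_L(a_j)}$ at the free times costs a factor at most $e^{C\eta n}$. By \eqref{shadow}, replacing $a_{j+l}$ with $f_c^l(x)$ in the blocks costs a factor at most $e^{\eta n}$.

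Now fix the positions of the bound intervals and sum over the labels. By \eqref{span}, the blocks contribute at most $e^{n(P^+(c,t)+\eta)}$; here we use that $P^+\geq0$. The leftover times contribute $O(e^{\eta n})$. There are at most $e^{\eta n}$ choices for the positions, and at most $e^{\eta n}$ parameters for each code. So the sum is $O(e^{n(P^+(c,t)+C\eta)})$, as required.

\smallskip
For $t<0$, choose $L$ with $P_L<P^+(c,t)+\eta$, so that \eqref{span} is again available. Now $|2z|^{-t}\leq e^{\psi_L(z)}$ for all $z$, and the same argument applies with all times declared free. \qed

\section{Copies of horseshoes in parameter space}\label{s:lower}

For $c\in\partial\M$, let $\mathcal S_c\subseteq\mathbb{R}^2$ be the closed convex hull of $(0,0)$ and of the points $(\chi_\mu,h_\mu)$, with $\mu$ ergodic on $J_c$. Such measures satisfy $\chi_\mu\geq0$ \cite{Pr} and Ruelle's inequality $h_\mu\leq2\chi_\mu$. So $\mathcal S_c$ is compact. By ergodic decomposition, it is the closure of the set of points $s(\chi_\mu,h_\mu)$, with $0\leq s\leq1$ and $\mu$ invariant on $J_c$. In particular,
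\begin{equation}\label{legendre}
P^+(c,t)=\max\{h-t\chi\ :\ (\chi,h)\in\mathcal S_c\}.
\end{equation}

\begin{definition}
A \emph{horseshoe} on a disk $B$ is a non-empty set $\HH$ of branches of some $f_c^{-m}$, each univalent near $\overline B$, such that $g(\overline B)\subseteq B$ and $|g'|<1$ on $\overline B$ for all $g\in\HH$. It has \emph{type $(\chi,h)$ up to $\eta$} if
$$\#\HH>e^{m(h-\eta)}\qquad\textup{and}\qquad\left|\tfrac1m\log|g'|+\chi\right|<\eta\quad\textup{on }\overline B,\textup{ for all }g\in\HH.$$
\end{definition}

The sets $g(\overline B)$ are pairwise disjoint. The fixed point of each branch is a repelling periodic point, so $B$ meets $J_c$. A horseshoe persists, with the same type, for all parameters $a$ near $c$, and its branches $g_a$ depend holomorphically on $a$.

We use Katok's theorem \cite{Ka} in the following form: an ergodic measure with $\chi_\mu>0$ gives rise, for every $\eta>0$, to a horseshoe of type $(\chi_\mu,h_\mu)$ up to $\eta$ (\cite{PU}, Theorem 11.6.1 and its proof).

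\begin{lemma}\label{horse}
Let $c\in\partial\M$ and $\eta>0$, and take two points of $\mathcal S_c$. There are parameters in $\partial\M$, arbitrarily close to $c$, which have two horseshoes on a common disk whose types are these two points, up to $\eta$.
\end{lemma}

\begin{proof}
We may assume that both points are convex combinations of $(0,0)$ and of finitely many points $(\chi_\mu,h_\mu)$ with $\mu$ ergodic and $\chi_\mu>0$. For each of the latter, take a horseshoe of that type up to $\eta/2$. These persist near $c$.

Parabolic parameters and Misiurewicz parameters are both dense in $\partial\M$. A Misiurewicz parameter close to a parabolic one has a repelling cycle with exponent as small as we like. This gives a horseshoe, with one branch, of type $(0,0)$ up to $\eta/2$. After one more perturbation within $\partial\M$, we have all these horseshoes $\HH_i$, on disks $B_i$ and with times $m_i$, for one parameter whose critical orbit is infinite.

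Let $g_i\in\HH_i$ have fixed point $x_i$. The iterated preimages of $x_i$ are dense in the Julia set, and none of them is the critical point. Composing a high power of $g_i$ with a local inverse branch at $x_i$, we get for all $i,j$ a univalent inverse branch which maps $\overline{B_i}$ into $B_j$.

Given weights $\lambda_i\geq0$ with sum $1$ and a large $l$, start from $B_1$, visit the disks in turn by these transitions, and return to $B_1$. At $B_i$, apply any $\lfloor\lambda_il/m_i\rfloor$ branches of $\HH_i$. The resulting compositions form a horseshoe on $B_1$. For large $l$, its type is the corresponding convex combination, up to $\eta$.
\end{proof}

\begin{lemma}\label{transfer}
Suppose that a horseshoe on $B$ persists over the closure of a disk $V$ which meets $\partial\M$. There are a closed disk $W\subseteq V$, integers $N,N'$, and branches $\gamma_a$ of $f_a^{-N'}$, univalent near $\overline B$ and holomorphic in $a\in V$, with the following property. For every holomorphic $y:V\to\overline B$, the equation
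$$f_a^N(a)=\gamma_a(y(a))$$
has exactly one solution in $W$, and it lies in the interior of $W$.
\end{lemma}

\begin{proof}
Let $x(a)$ be the fixed point of a branch $g_a$ of the horseshoe. The functions $a\mapsto f_a^N(a)$ do not form a normal family on $V$. By Montel's theorem, they cannot all omit $\pm x(a)$. So for some $N$, the function $f_a^N(a)-x(a)$ has a zero in $V$. This zero is simple, by transversality at Misiurewicz parameters (\cite{DH2}, Chapter V).

Let $W$ be a closed disk around it which contains no other zero, and let $\gamma_a$ be a high power of $g_a$. Then $|\gamma_a(y(a))-x(a)|<|f_a^N(a)-x(a)|$ on $\partial W$ for every $y$, and Rouch\'e's theorem applies.
\end{proof}

\begin{proposition}\label{lower}
For $c\in\partial\M$, $t\in\mathbb{R}$ and every neighborhood $U$ of $c$,
$$\liminf_{n\to\infty}\frac1n\log Z_n(t,U)\geq P^+(c,t).$$
\end{proposition}

\begin{proof}
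Let $(\chi,h)\in\mathcal S_c$ and $\eta>0$. By Lemma \ref{horse}, some $c'\in\partial\M$ in the interior of $U$ has a horseshoe $\HH$ of this type up to $\eta$, with disk $B$ and time $m$. Since $B$ meets the Julia set, $f_{c'}^k(B)$ contains $\zeta(c')$ for all large $k$. So on a small disk $V\subseteq U$ around $c'$ there are, for $m$ consecutive values of $k$, holomorphic functions $\xi_k:V\to B$ with $f_a^k(\xi_k(a))=\zeta(a)$.

Apply Lemma \ref{transfer}, and write a large $n$ as $N+N'+lm+k$. For each composition $g_a$ of $l$ branches of $\HH$, the function $y(a):=g_a(\xi_k(a))$ gives a parameter $a\in X_n\cap W$. Different compositions have disjoint images, so they give different parameters.

For these parameters, the derivatives along the first $N+N'$ steps and along the last $k$ steps of the orbit are bounded above and below; for the first steps we use Proposition \ref{deriv}. Hence
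$$Z_n(t,U)\geq C^{-1}\exp\big(lm(h-\eta-t\chi-|t|\eta)\big),$$
and the claim follows from \eqref{legendre}.
\end{proof}

\subsection{Proof of Theorem \ref{means}}
Let $2^{-n}\leq\log\rho<2^{1-n}$, and cut the circle $|w|=\rho$ into $2^n$ equal arcs, centered at the angles of the points $a\in X_n$. By Koebe's theorem, on the arc of $a$ we have $|\Phi_M'|\asymp2^n\dist(a,\M)$ and $|\Phi_M-a|\leq C\dist(a,\M)$. The last quantity tends to zero uniformly as $n\to\infty$.

By \eqref{size}, the integral of $|\Phi_M'|^t$ over the part of the circle mapped into $B(c,\epsilon)$ lies between
$$2^{n(t-1)+o(n)}Z_n(t,B(c,\epsilon/2))\qquad\textup{and}\qquad2^{n(t-1)+o(n)}Z_n(t,B(c,2\epsilon)).$$
The local formula now follows from Propositions \ref{upper} and \ref{lower}.

These two propositions also show that $P^+(\cdot,t)$ is upper semicontinuous on $\partial\M$, so it attains its maximum. By compactness, $\frac1n\log Z_n(t,\C)$ converges to this maximum. Finally, $P(c,t)\geq0$ at parabolic parameters, so the maximum of $P^+$ is also the maximum of $P$. \qed

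\section{The dimension spectrum}\label{s:dim}

Fix $U$ and $\alpha$, and put $\chi_0:=\log2/\alpha$. By the description of $\mathcal S_c$,
$$F_U(\alpha)=\sup\{h/\chi\ :\ c\in U\cap\partial\M,\ (\chi,h)\in\mathcal S_c,\ \chi>\chi_0\}.$$

\begin{proposition}\label{dimup}
$\Hdim\{a\in U\cap\M:\underline d(\nu_M,a)<\alpha\}\leq F_U(\alpha)$.
\end{proposition}

\begin{proof}
Fix $s>F_U(\alpha)$, $\chi_1>\chi_0$ and $c\in U\cap\partial\M$. By Lemma \ref{dimrate} and countable stability of dimension, it is enough to find an open neighborhood $V$ of $c$ such that
$$E:=\{a\in V\cap\M\ :\ \liminf_{n\to\infty}r_n(a)e^{\chi_1n}=0\}$$
has dimension at most $s$.

The half-line $\{(\chi_1,h):h\geq s\chi_1\}$ is disjoint from the compact convex set $\mathcal S_c$. So they are strictly separated by a line, which can be taken non-vertical. By \eqref{legendre}, its slope $t$ satisfies $P^+(c,t)<(s-t)\chi_1$; in particular $t<s$. By Proposition \ref{upper} and \eqref{size}, there are $V$ and $\kappa>0$ such that, for large $n$,
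\begin{equation}\label{sumt}
\sum_{b\in X_n\cap V}\dist(b,\M)^t\leq e^{n((s-t)\chi_1-\kappa)}.
\end{equation}

Let $a\in E$. The sequence $r_n(a)e^{\chi_1n}$ reaches a new minimum infinitely often. At all large such $n$,
$$r_n(a)\leq e^{-\chi_1n}\qquad\textup{and}\qquad r_{n-1}(a)\geq e^{\chi_1}r_n(a).$$
Let $b'$ be a point of $\{G_M=2^{-n}\}$ closest to $a$. By Koebe's theorem, the external ray through $b'$ reaches $\{G_M=2^{1-n}\}$ within distance $C\dist(b',\M)$ of $b'$. So $r_{n-1}(a)\leq r_n(a)+C\dist(b',\M)$, and hence $\dist(b',\M)\asymp r_n(a)$. By Koebe's theorem again, the point $b\in X_n$ closest to $b'$ in angle satisfies
$$|a-b|\leq C\dist(b,\M),\qquad\dist(b,\M)\leq Ce^{-\chi_1n}.$$

Thus every point of $E$ lies, for infinitely many $n$, in a disk $B(b,C\dist(b,\M))$ with $b\in X_n\cap V$ and $\dist(b,\M)\leq Ce^{-\chi_1n}$. By \eqref{sumt} and $s>t$, the $s$-th powers of the radii of the disks of level $n$ add up to $O(e^{-\kappa n})$. So $E$ has zero $s$-dimensional Hausdorff measure.
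\end{proof}

\begin{proposition}\label{dimlow}
$\Hdim\{a\in U\cap\M:\underline d(\nu_M,a)=\overline d(\nu_M,a)=\alpha\}\geq F_U(\alpha)$.
\end{proposition}

\begin{proof}
Let $c\in U\cap\partial\M$ and $(\chi,h)\in\mathcal S_c$, with $\chi>\chi_0$ and $\delta:=h/\chi\in(0,2]$. For small $\eta$, the points $(\chi_0\pm\eta)(1,\delta)$ belong to $\mathcal S_c$. By Lemma \ref{horse}, there are horseshoes $\HH_\pm$ of these types up to $\eta$, on a common disk $B$, which persist over the closure of a disk $V\subseteq U$ meeting $\partial\M$. The branches of $\HH_+$ have exponents in $(\chi_0,\chi_0+2\eta)$, and those of $\HH_-$ have exponents in $(\chi_0-2\eta,\chi_0)$. If $m_\pm$ are their times, then $\#\HH_\pm\geq e^{m_\pm(\delta\chi_0-3\eta)}$.

We use $\HH_+\sqcup\HH_-$ as an alphabet. For a finite word $u$, let $g_{u,a}$ be the composition of its letters, the first letter being outermost, and let $|u|$ be the total time. An infinite word $w$, with prefixes $u_k$, determines the point $y_w(a)\in\bigcap_kg_{u_k,a}(\overline B)$. It depends holomorphically on $a$ and continuously on $w$. Let $a(w)\in W$ be the zero of
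$$H_w(a):=f_a^N(a)-\gamma_a(y_w(a))$$
given by Lemma \ref{transfer}. It lies in $\M$, and by uniqueness it depends continuously on $w$.

\smallskip
(1) We first select words with exponent exactly $\chi_0$. For each finite word $u$, fix an infinite extension, and let $a^u$ be its parameter. Put
$$e(u):=-\log|g_{u,a^u}'(y_0)|-\chi_0|u|,$$
where $y_0$ is the center of $B$. Call $w$ \emph{balanced} if each prefix $u$ is followed by a letter of $\HH_-$ when $e(u)>0$, and by a letter of $\HH_+$ otherwise.

Let $w$ be balanced and $a=a(w)$, and put
$$e_k:=\log|Df_a^{|u_k|}(y_w(a))|-\chi_0|u_k|.$$
Then $e_k=e(u_k)+o(k)$. Indeed, changing the base point costs $O(1)$ by Koebe's theorem. Changing the parameter costs $O(k|a^{u_k}-a|)=o(k)$, because $\log|g'_{u_k,a}(y_0)|$ is a harmonic function of $a\in V$ of size $O(k)$. The increments $e_{k+1}-e_k$ are bounded; they are negative if $e(u_k)>0$ and positive otherwise. It follows that $e_k=o(k)$.

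The orbit of $y_w(a)=f_a^{N+N'}(a)$ avoids $0$, so $0$ is not periodic and $Df_a^{N+N'}(a)\neq0$. Let $n_k:=N+N'+|u_k|$. For large $k$, a neighborhood of $a$ is mapped univalently onto $B$ by $f_a^{n_k}$, and $f_a^{n_k}(a)$ lies in a fixed compact subset of $B\cap J_a$. Since $B$ contains an escaping point, Koebe's theorem gives a fixed $n'$ such that
$$C^{-1}s_{n_k+n'}(a)\leq|Df_a^{n_k}(a)|^{-1}\leq Cs_{n_k}(a).$$
The $n_k$ have bounded gaps, so $\frac1n\log(1/s_n(a))\to\chi_0$. By Lemma \ref{dimrate} and Corollary \ref{locdim}, both local dimensions of $\nu_M$ at $a$ equal $\alpha$.

\smallskip
(2) We now bound the dimension. Choose a balanced word at random, taking each letter uniformly in the allowed horseshoe. A prefix $u$ has probability at most $e^{-(\delta\chi_0-3\eta)|u|}$.

Let $w\neq w'$ be balanced, with longest common prefix $u$. Their next letters are different branches of the same horseshoe, so these have disjoint images. By Koebe's theorem,
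$$|H_{w'}(a)-H_w(a)|\geq C^{-1}e^{-(\chi_0+2\eta)|u|}\qquad\textup{for all }a\in W.$$
The functions $H_{w'}$ are uniformly Lipschitz on $W$. Taking $a=a(w)$, we get
$$|a(w)-a(w')|\geq C^{-1}e^{-(\chi_0+2\eta)|u|}.$$
By the mass distribution principle, the parameters of balanced words form a set of dimension at least $(\delta\chi_0-3\eta)/(\chi_0+2\eta)$. This tends to $\delta$ as $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{spectrum}}
The first formula follows from Proposition \ref{dimup}, from Proposition \ref{dimlow} applied to each $\alpha'<\alpha$, and from the left continuity of $F_U$. The second follows from Proposition \ref{dimlow} and from Proposition \ref{dimup} applied to each $\alpha'>\alpha$. \qed

\end{document}
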